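# Limits of 3-manifold groups are finitely presented unless they contain ℤ≀ℤ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Groves, Hull and Liang proved that the 3-manifold groups form an equationally noetherian family. We prove the stronger statement that a limit group over this family is finitely presented, and even coherent, exactly when it does not contain $\mathbb Z\wr\mathbb Z$. The exception comes only from Sol geometry. We also prove that all limit groups over discrete subgroups of $\mathrm{PSL}_2(\mathbb C)$ are finitely presented. Finally, we extend equational noetherianity to algebraic graphs of groups, which include the irreducible graph manifolds of every dimension.

## 1. Introduction

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. We write "a.s." for "for $\omega$-almost all $i$", and $\Gamma^*$ for the ultraproduct of groups $\Gamma_i$.

Let $G$ be finitely generated, and let $\phi_i\colon G\to\Gamma_i$ be homomorphisms to members of a family $\mathcal G$. The image $L$ of the induced map $G\to\Gamma^*$ is a *limit group over* $\mathcal G$. The sequence *factors* if a.s. $\phi_i$ factors through $G\to L$.

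The family is *equationally noetherian* if every system of equations in finitely many variables has a finite subsystem with the same solutions in every member of $\mathcal G$. Equivalently, every sequence factors [GH, Theorem 3.7].

If $L$ is finitely presented, the sequence factors. The converse fails: $\mathrm{PSL}_2(\mathbb C)$ is equationally noetherian but contains $\mathbb Z\wr\mathbb Z$.

### Previous results

Answering a question of Agol and Liu [AL], Groves, Hull and Liang proved that the family of all 3-manifold groups is equationally noetherian [GHL, Theorem A].

Finite presentability of limit groups was known for free groups [KM, Se], for the family of Fuchsian groups (Liang [Li]), and consequently for Seifert manifolds with orientable hyperbolic base [GHL, §3]. To my knowledge it was not known for the family of hyperbolic 3-manifold groups, or for the family of graph manifold groups.

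Each compact 3-manifold group is now known to be linear, in a dimension depending on the manifold [W, X]. Even a uniform bound on the dimension would give only equational noetherianity, as the example of $\mathrm{PSL}_2(\mathbb C)$ shows.

### New results

A *Kleinian group* is any discrete subgroup of $\mathrm{PSL}_2(\mathbb C)$, possibly trivial or with torsion. A *basic group* is a finitely generated group with a virtually polycyclic normal subgroup whose quotient is Kleinian. A *Sol-limit group* is a limit group over the lattices of the Lie group Sol; such a group is metabelian.

Let $\mathcal C$ be the smallest class that contains the basic groups and is closed under:

- passing to finite-index overgroups;
- forming fundamental groups of finite graphs of groups with virtually polycyclic edge groups.

Define $\mathcal C^+$ in the same way, starting from the basic groups and the Sol-limit groups.

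**Theorem 1.** *Let $G$ be finitely generated, let $M_i$ be arbitrary connected 3-manifolds, and let $L$ be the limit group of homomorphisms $\phi_i\colon G\to\pi_1M_i$.*

*(a) The group $L$ lies in $\mathcal C^+$, and the sequence factors.*

*(b) The following are equivalent:*

1. *$L$ is finitely presented;*
2. *every finitely generated subgroup of $L$ is of type $F_\infty$;*
3. *$L$ does not contain $\mathbb Z\wr\mathbb Z$;*
4. *$L\in\mathcal C$.*

*(c) These conditions hold if no $\phi_i(G)$ contains a lattice of Sol. On the other hand, $\mathbb Z\wr\mathbb Z$ is a Sol-limit group.*

The assertion that the sequence factors is the main theorem of [GHL]. We reprove it rather than assume it. The first step extends Liang's theorem from dimension two to dimension three.

**Theorem 2.** *Every limit group over the family of all Kleinian groups lies in $\mathcal C$. In particular it is finitely presented and coherent.*

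The theorem of [GHL] replaces $G$ by a finitely presented group mapping onto $G$. We obtain finitely presented *quotients* of $G$.

**Corollary 3.** *Every finitely generated group $G$ has finitely many quotients in $\mathcal C$ such that every homomorphism from $G$ to a 3-manifold group, whose image contains no lattice of Sol, factors through one of them. The same holds for homomorphisms to Kleinian groups.*

Our last theorem extends [GHL] beyond dimension three. An action on a tree is *$k$-acylindrical* if segments of length greater than $k$ have trivial pointwise stabilizer. For $n,d,k\ge1$, let $\mathcal A(n,d,k)$ be the family of fundamental groups of $k$-acylindrical graphs of groups such that, for some field $K$:

- each vertex group $\Gamma_v$ is a subgroup of $\mathrm{GL}_n(K)$;
- the image in $\Gamma_v$ of each incident edge group is cut out in $\Gamma_v$ by polynomials of degree at most $d$ in the matrix entries;
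- the isomorphism between the two images of each edge group, and its inverse, are given by polynomials of degree at most $d$ in the matrix entries.

**Theorem 4.** *The family $\mathcal A(n,d,k)$ is equationally noetherian.*

A related result of Valiunas [V, Proposition 7.11] concerns a single graph of groups whose edge isomorphisms extend to homomorphisms of the vertex groups.

**Corollary 5.** *For each $n$, the fundamental groups of irreducible graph $n$-manifolds, in the sense of Frigerio, Lafont and Sisto, form an equationally noetherian family. In particular they are Hopfian.*

This answers the Hopf question of [FLS, §12.1] in the irreducible case.

### Sources of the ideas

The main imported tool is the Groves–Hull version [GH] of Sela's shortening theory, and the induction in Lemma 2.4 follows Sela [Se]. The coned-off space of §3 is a variant of Farb's [F], and the forest used there is related to the cut point tree of [GHL]. In §4, an area estimate replaces the long finite generation argument of [GHL]. Such estimates are familiar from de Rham quasimorphisms [BG] and stable commutator length [CH].

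## 2. Preliminaries

Standard facts about 3-manifolds, including geometrization, can be found in [AFW]. Actions on trees are without inversions.

**Lemma 2.1.** *Let $\mathcal D$ be $\mathcal C$ or $\mathcal C^+$.*

1. *Suppose that a finitely generated group $L$ acts on a tree with virtually polycyclic edge stabilizers, and that all finitely generated subgroups of vertex stabilizers lie in $\mathcal D$. Then $L\in\mathcal D$.*
2. *The class $\mathcal D$ is closed under finitely generated subgroups.*
3. *Groups in $\mathcal C$ are of type $F_\infty$.*
4. *A finitely generated central extension of a group in $\mathcal C$ lies in $\mathcal C$.*

*Proof.* (1) There is an invariant subtree with finite quotient. Its vertex stabilizers are finitely generated, because $L$ and the edge stabilizers are.

(2) Induct on the construction of a member of $\mathcal D$, using (1).

(3) Finitely generated Kleinian groups are of type $F_\infty$, by Selberg's lemma and Scott's compact core theorem [Sc]. So are virtually polycyclic groups. The property is preserved by extensions, by finite-index overgroups and by finite graphs of groups.

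(4) The quotient is finitely presented, so the kernel is the normal closure of a finite set. Being central, the kernel is finitely generated. Now take preimages of all the groups in a construction of the quotient. ∎

### The results of Groves and Hull

A family of groups acting on $\delta$-hyperbolic geodesic spaces, with $\delta$ fixed, is *uniformly acylindrical* if the following holds. For each $\varepsilon$ there are $R,N$, the same for all members, such that at most $N$ elements move each of two points at distance at least $R$ by at most $\varepsilon$. As in [GH], we also require one action to be non-elementary; this is clear for each family we use. For fixed $k$, the $k$-acylindrical actions on trees form such a family [GH, §2].

A sequence $(\phi_i)$ is *non-divergent* if there are points $o_i$ with $\lim_\omega d(o_i,\phi_i(g)o_i)<\infty$ for all $g\in G$. A limit group is *non-divergent* if it is isomorphic to the limit group of such a sequence.

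**Theorem 2.2** ([GH, Theorem B and Corollary C]). *A uniformly acylindrical family is equationally noetherian if all non-divergent sequences factor. The free products of members of an equationally noetherian family form an equationally noetherian family.*

Over an equationally noetherian family there is no infinite chain of proper epimorphisms between limit groups. Indeed, write the groups as $F/N_j$, with $F$ free of finite rank. The system $\bigcup_jN_j$ is equivalent to a finite subsystem in every member of the family, hence in every ultraproduct. So the $N_j$ stabilize. We call this the *chain condition*.

**Theorem 2.3** ([GH, §§5–6, especially Lemmas 6.4–6.7]). *Let $L$ be a limit group over a uniformly acylindrical, equationally noetherian family $\mathcal G$. There are an epimorphism $\pi\colon L\to Q$ to a limit group over $\mathcal G$, and a decomposition of $L$ as a finite graph of groups with finite edge groups, such that each vertex group $D$ satisfies one of the following.*

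1. *$D$ is a non-divergent limit group over $\mathcal G$.*
2. *$\pi$ is not injective on $D$, and $D$ is the fundamental group of a finite graph of groups with finitely generated virtually abelian edge groups. Each vertex group of this graph is virtually abelian, or is an extension of a compact 2-orbifold group with finite kernel, or is mapped injectively by $\pi$.*

In the terminology of [GH], the two decompositions are the Linnell decomposition and the modular splitting. The map $\pi$ is the shortening quotient of $L$, obtained by gluing those of the groups $D$. The shortening quotient of $D$ is injective on rigid vertex groups, and it is proper unless its defining sequence is non-divergent. Finite generation of the edge groups comes from [GH, Lemma 6.7] and the chain condition.

**Lemma 2.4.** *Let $\mathcal G$ be uniformly acylindrical and equationally noetherian, and let $\mathcal D$ be $\mathcal C$ or $\mathcal C^+$. If all non-divergent limit groups over $\mathcal G$ lie in $\mathcal D$, then all limit groups over $\mathcal G$ do.*

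*Proof.* Otherwise the chain condition gives a limit group $L\notin\mathcal D$ all of whose proper limit quotients lie in $\mathcal D$. Apply Theorem 2.3.

A group $D$ of the first kind lies in $\mathcal D$ by hypothesis. If $D$ is of the second kind, then $\pi$ is proper, so $Q\in\mathcal D$. The vertex groups of $D$ are finitely generated, and each is virtually basic or embeds in $Q$. Thus $D\in\mathcal D$ in both cases, and so $L\in\mathcal D$, a contradiction. ∎

### Non-divergent actions on trees

Suppose that the $\Gamma_i$ act on trees $T_i$, and that $L\le\Gamma^*$ comes from a non-divergent sequence. The ultraproduct of the graphs $T_i$ has no cycles, and $L$ preserves one of its components $T$.

Let $\Gamma^\circ\le\Gamma^*$ be the stabilizer of $T$. It contains every element of $\Gamma^*$ that takes some vertex of $T$ into $T$. So the vertex and edge stabilizers in $\Gamma^\circ$ are the ultraproducts of those in the $\Gamma_i$. Also, two vertices or edges of $T$ are in the same orbit exactly when their coordinates a.s. are. Bass–Serre theory for $\Gamma^\circ$ and finite generation of $L$ now give the following.

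**Lemma 2.5.** *We have $L\le\Delta\le\Gamma^*$, where $\Delta$ is the fundamental group of a graph of groups over a finite connected graph $Y$. The graph $Y$ is a.s. a subgraph of $\Gamma_i\backslash T_i$. Its vertex groups $\Gamma_v^*$, edge groups $P_e^*$, edge maps and stable letters $t_e$ are the ultraproducts of corresponding data in the $\Gamma_i$.* ∎

## 3. Kleinian groups

Write $d$ for the metric of $\mathbb H^3$ and $N_c$ for closed $c$-neighbourhoods. Geodesic triangles in $\mathbb H^3$ are 1-slim. Exponential convergence of geodesics gives the following standard fact.

$(*)$ *For $c,\eta>0$ there is $\ell(c,\eta)$ with this property. If a geodesic segment lies in $N_c(U)$ for a convex set $U$, then its points at distance at least $\ell(c,\eta)$ from both ends lie in $N_\eta(U)$.*

### Thin parts

Let $\mu\le1$ be a Margulis constant: in any Kleinian group, the elements moving a given point by at most $\mu$ generate an elementary group. Put $s=\mu/2$.

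Call an isometry *regular* if its order is at least 7 or infinite. By the classification of elementary Kleinian groups, two regular elements of such a group have the same fixed set in $\partial\mathbb H^3$.

Let $\Gamma$ be Kleinian. For the fixed set $\xi\subset\partial\mathbb H^3$ of a regular element of $\Gamma$, put
$$U_\xi=\{x: d(x,gx)\le s\text{ for some regular } g\in\Gamma\text{ with fixed set }\xi\}.$$
Let $\mathcal U$ be the collection of non-empty sets $U_\xi$. Each is a horoball or a tube of radius $\ge0$ about a geodesic, so it is convex. Its stabilizer has an abelian subgroup of index at most 6.

Distinct members of $\mathcal U$ are more than $s$ apart. Otherwise a midpoint between them would be moved at most $\mu$ by two regular elements with different fixed sets.

Call a point *thick* if it lies in no member of $\mathcal U$. Fix $o\in\mathbb H^3$. Choose an open neighbourhood $W$ of $1$ in $\mathrm{PSL}_2(\mathbb C)$ whose non-trivial elements are regular and move $o$ by less than $s$. Then
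$$\Gamma\cap W=\{1\}\quad\text{whenever } o \text{ is thick.}\tag{1}$$
By compactness and conjugation, there is a function $\nu$, independent of $\Gamma$, such that
$$\#\{g\in\Gamma:d(z,gz)\le r\}\le \nu(r)\quad\text{for every thick } z.\tag{2}$$

Let $\widehat X_\Gamma$ be the graph with vertex set $\mathbb H^3$ in which two distinct points are adjacent if they are at distance at most 1 or lie in a common member of $\mathcal U$. Its metric satisfies $\hat d\le d+1$.

**Lemma 3.1.** *The actions of the Kleinian groups $\Gamma$ on the graphs $\widehat X_\Gamma$ are uniformly acylindrical.*

*Proof.* We have coned off convex sets. So by [KR, Corollary 2.4] there are universal constants $\delta,H$ such that $\widehat X_\Gamma$ is $\delta$-hyperbolic, and each $\mathbb H^3$-geodesic $[x,y]$ is within $\hat d$-Hausdorff distance $H$ of any $\widehat X_\Gamma$-geodesic with the same ends.

It suffices to check acylindricity at vertices. Given $\varepsilon$, put $\ell=\ell(2,s/4)$ and $\rho=\varepsilon+H+\ell+4$. Suppose that $\hat d(x,y)\ge2\rho+10$. Let $E\subset\Gamma$ be a finite set of elements that move both $x$ and $y$ by at most $\varepsilon$ in $\hat d$. We bound $|E|$ in terms of $\varepsilon$.

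Put $\gamma=[x,y]$. By hyperbolicity there is an integer $D=D(\varepsilon)$ with $\hat d(z,gz)\le D$ for all $z\in\gamma$ and $g\in E$.

*Choice of a point.* Take $z_0\in\gamma$ at $\hat d$-distance at least $\rho+3$ from both ends. If $d(z_0,U)<s/2$ for some $U\in\mathcal U$, move along $\gamma$ until the distance to $U$ equals $s/2$. This is possible because $N_{s/2}(U)$ has $\hat d$-diameter at most 3. In either case we obtain $z\in\gamma$ with
$$\hat d(z,x),\ \hat d(z,y)\ge\rho,\qquad d(z,U)\ge s/2\ \text{ for all }U\in\mathcal U.$$

*Its images are close to $\gamma$.* Let $g\in E$. The segment $[x,gx]$ lies within $\hat d$-distance $\varepsilon+H$ of $gx$, so $d(gz,[x,gx])\ge\ell+3$. The same holds for $[y,gy]$. Quadrilaterals are 2-slim, so the subsegment of $g\gamma$ of radius $\ell$ about $gz$ lies in $N_2(\gamma)$. By $(*)$ there is $z_g\in\gamma$ with $d(gz,z_g)\le s/4$. Hence
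$$\hat d(z,z_g)\le D+1,\qquad d(z_g,U)\ge s/4\ \text{ for all }U\in\mathcal U.$$

*Counting.* Let $[p,q]\subset\gamma$ be the convex hull of the points $z_g$, and put $m=2D+2$. Since $\hat d(p,q)\le m$, there is a broken geodesic from $p$ to $q$ with at most $m$ segments $\sigma_j$, each of length at most 1 or contained in a member of $\mathcal U$.

By slimness, the segments $I_j=[p,q]\cap N_m(\sigma_j)$ cover $[p,q]$. If $\sigma_j$ has length at most 1, then $I_j$ has length at most $2m+1$. Otherwise $(*)$ shows that each $z_g\in I_j$ is within $\ell(m,s/8)$ of an end of $I_j$.

So the points $gz$ lie in at most $2m$ balls of radius $r=2m+2+\ell(m,s/8)$. Since $z$ is thick, (2) gives $|E|\le2m\,\nu(2r)$. ∎

**Lemma 3.2.** *Every non-divergent limit group for these actions lies in $\mathcal C$.*

*Proof.* Let $L\le\Gamma^*$ come from a non-divergent sequence. We work with points $x=(x_i)$ of the ultrapower of $\mathbb H^3$, and use three definitions.

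- A *thin set* is a sequence $U=(U_i)$ with $U_i\in\mathcal U_i$, up to a.s. equality.
- A *galaxy* is a class of the equivalence relation $\lim_\omega d(x_i,y_i)<\infty$.
- A galaxy is *thick* if it contains a point whose coordinates are a.s. thick.

Let $F$ be the bipartite graph whose vertices are the thick galaxies and the thin sets, with an edge whenever a thick galaxy meets a thin set. The group $\Gamma^*$ acts on $F$.

*The graph $F$ is a forest.* Suppose that $B^0,U^1,B^1,\dots,U^m,B^m=B^0$ is an embedded cycle, where the $B^j$ are galaxies and $m\ge2$. Choose $x^j\in B^j$ with $x^m=x^0$. By convexity there is $c$ such that a.s. $[x_i^{j-1},x_i^j]\subset N_c(U^j_i)$ for all $j$. The lengths of these segments tend to infinity along $\omega$.

For $0<j<m$, consider the initial subsegment of $[x_i^j,x_i^{j+1}]$ whose length is the Gromov product $(x_i^{j-1}\mid x_i^{j+1})_{x_i^j}$. It lies in $N_{c+2}(U_i^j)\cap N_{c+2}(U_i^{j+1})$. These two members of $\mathcal U_i$ are more than $s$ apart, so by $(*)$ its length is less than $2\ell(c+2,s/2)$.

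We thus have closed broken geodesics with arbitrarily long segments and bounded Gromov products at the break points. This contradicts the local-to-global principle in $\mathbb H^3$.

*The group $L$ preserves a component of $F$.* Each point $x$ is either thick or lies in a unique thin set. Let $f(x)$ be its galaxy in the first case and that thin set in the second. The map $f$ is equivariant.

Suppose that $x_i$ and $y_i$ are a.s. adjacent in $\widehat X_{\Gamma_i}$. If $x$ and $y$ lie in a common thin set, then $f(x)=f(y)$. Otherwise a.s. $d(x_i,y_i)\le1$ and $[x_i,y_i]$ contains a thick point. Then $x$ and $y$ lie in one thick galaxy, and each of $f(x),f(y)$ is equal or adjacent to it.

By non-divergence, $f$ therefore maps some $L$-orbit into a single component of $F$.

*Stabilizers.* The stabilizer of a thin set has an abelian subgroup of index at most 6.

For a thick galaxy, conjugate the $\Gamma_i$ so that the galaxy contains the constant point $o$ and $o$ is a.s. thick. On its stabilizer, $g\mapsto\lim_\omega g_i$ is a well-defined homomorphism to $\mathrm{PSL}_2(\mathbb C)$. By (1), only the identity is sent into $W$. So the stabilizer is isomorphic to a Kleinian group.

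Edge stabilizers are therefore virtually abelian Kleinian groups, which are finitely generated. Lemma 2.1(1) gives $L\in\mathcal C$. ∎

**Proof of Theorem 2.** By Lemma 3.2, non-divergent limit groups are finitely presented, so non-divergent sequences factor. Now apply Lemma 3.1, Theorem 2.2 and Lemma 2.4. Coherence follows from Lemma 2.1. ∎

## 4. The torus decomposition

Throughout this section $H_1$ is the abelianization of an abstract group. In particular, an element of an ultraproduct dies in $H_1$ only if its coordinates are a.s. products of a *fixed* number of commutators.

**Lemma 4.1.** *Let $\Lambda_i$ be Kleinian groups. Let $P_{1,i},\dots,P_{m,i}$ be the stabilizers of $m$ pairwise inequivalent parabolic fixed points of $\Lambda_i$, and assume that their non-trivial elements are parabolic. Then the kernel of*
$$P_1^*\oplus\dots\oplus P_m^*\longrightarrow H_1(\Lambda^*)$$
*is finitely generated.*

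*Proof.* First consider a single group $\Lambda$. At each parabolic fixed point, take the open horoball on whose boundary the shortest parabolic translation has Euclidean length 1. By Shimizu's lemma these horoballs are disjoint.

Use the upper half-space model $\mathbb C\times\{t>0\}$, normalized so that the horoball of $P_1$ is $\{t>1\}$. Then $P_1$ is a group of translations of $\mathbb C$, and $|p|\ge1$ for every non-trivial $p\in P_1$.

We claim that there is a universal constant $C$ with the following property. If $p_j\in P_j$ and $p_1\cdots p_m$ is a product of $g\ge1$ commutators, then
$$|p_1|\le C\pi(4g+3m-4).\tag{3}$$

We may assume that $p_1$ is non-trivial. Let $u$ be a unit real-linear coordinate on $\mathbb C$ in the direction of $p_1$. Fix a smooth function $\psi(t)$ equal to 0 for $t\le2$ and to 1 for $t\ge3$. The form $\beta=\psi(t)\,du$ on $\{t>1\}$ is $P_1$-invariant. Extend it $\Lambda$-invariantly to the translates of this horoball, and by zero elsewhere. The result is smooth, and $\|d\beta\|\le C:=\max t^2|\psi'(t)|$.

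Let $\Sigma$ be the oriented surface of genus $g$ with $m$ boundary components. There is a homomorphism $\pi_1\Sigma\to\Lambda$ that sends the boundary loops to the $p_j$. Triangulate $\Sigma$ with one vertex on each boundary component and no others. This takes $4g+3m-4$ triangles.

Choose $y_j$ in the horoball of $P_j$, with $y_1$ at height at least 3. Map $\widetilde\Sigma$ equivariantly to $\mathbb H^3$ by geodesic triangles, so that a lift of the $j$th boundary edge goes to $[y_j,p_jy_j]$.

Horoballs are convex. So the integral of $\beta$ over this edge is $|p_1|$ for $j=1$, and is 0 for $j\ne1$. Each triangle has area at most $\pi$, and Stokes' theorem gives (3).

By (3), the projection of our kernel to $P_1^*$ lies in the subgroup $\{p:\lim_\omega|p_i|<\infty\}$. Taking limits embeds this subgroup in $\mathbb C$, and all non-zero elements of the image have modulus at least 1. So it is free abelian of rank at most 2. The same holds for each of the $m$ coordinates. ∎

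Let $\mathcal N$ be the class of closed orientable irreducible 3-manifolds with non-trivial JSJ decomposition such that:

- each piece is hyperbolic, or is Seifert fibred over an orientable hyperbolic orbifold;
- no JSJ torus has the same piece on both sides.

Every closed orientable irreducible non-geometric 3-manifold has a cover of degree at most 8 in $\mathcal N$. A cover of degree at most 4 achieves the first condition ([WZ, Lemma 2.4], [GHL, §3.3]). A further cover of degree at most 2 makes the JSJ graph bipartite.

For $M\in\mathcal N$, write $\Gamma_v$ and $P_e$ for the vertex and edge groups. Let $Z_v$ be the centre of $\Gamma_v$. It is trivial for a hyperbolic piece and is the fibre subgroup for a Seifert piece. We use four standard facts.

- **(J1)** The action on the Bass–Serre tree is 2-acylindrical [WZ, Lemma 2.4].
- **(J2)** If $e$ joins $v$ to $w$, then $Z_v,Z_w\le P_e$ and $Z_v\cap Z_w=1$.
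- **(J3)** The group $\Gamma_v/Z_v$ can be realized as a Kleinian group so that the groups $P_e/Z_v$, for the edges $e$ at $v$, are purely parabolic stabilizers of inequivalent points. For a Seifert piece, use a finite-area hyperbolic structure on the base.
- **(J4)** The group $Z_v$ injects into $H_1(\Gamma_v)$. For a Seifert piece, this holds because the base is orientable and has non-empty boundary.

**Proposition 4.2.** *Every limit group over the fundamental groups of manifolds in $\mathcal N$ lies in $\mathcal C$.*

*Proof.* By (J1), Theorem 2.2 and Lemma 2.4, it suffices to treat a non-divergent limit group $L$. Take $L\le\Delta$ and $Y$ as in Lemma 2.5. The graph $Y$ has no loops. Facts (J2) and (J4) pass to the ultraproducts; for (J4), use the natural map $H_1(\Gamma_v^*)\to\prod_\omega H_1(\Gamma_{v,i})$.

Fix an edge $e_0$ of $Y$, with ends $v_0$ and $w_0$. We claim that the kernel of $P_{e_0}^*\to H_1(\Delta)$ is finitely generated.

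Write the edge groups additively. Let $R$ be the group of families $(x_{v,e})$, with $x_{v,e}\in P_e^*$ for each incident pair $(v,e)$, such that:

- $\sum_{e\ni v}x_{v,e}=0$ in $H_1(\Gamma_v^*)$, for every vertex $v$;
- $x_{v,e}+x_{w,e}=0$, for every edge $e\ne e_0$ with ends $v,w$.

Abelianizing the presentation of $\Delta$ shows that our kernel is the image of $R$ under $x\mapsto x_{v_0,e_0}+x_{w_0,e_0}$.

By (J3) and Lemma 4.1, the natural map
$$R\longrightarrow\bigoplus_v\ \bigoplus_{e\ni v}P_e^*/Z_v^*$$
has finitely generated image. It is also injective. Indeed, suppose that $x_{v,e}\in Z_v^*$ for all $(v,e)$. For $e\neq e_0$ we get $x_{v,e}\in Z_v^*\cap Z_w^*=0$. The condition at $v_0$ then says that $x_{v_0,e_0}\in Z_{v_0}^*$ dies in $H_1(\Gamma_{v_0}^*)$, so it is zero by (J4). The same holds at $w_0$. Thus $R$ is finitely generated, which proves the claim.

Now let $P$ be any $\Delta$-conjugate of an edge group. The map $L\cap P\to H_1(\Delta)$ has finitely generated kernel by the claim. Its image lies in the image of $L$, which is a finitely generated abelian group. So $L\cap P$ is finitely generated.

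Hence $L$ acts on the Bass–Serre tree of $\Delta$ with finitely generated abelian edge stabilizers. Every finitely generated subgroup of $\Gamma_v^*$ is a central extension of a limit group over Kleinian groups, so it lies in $\mathcal C$ by Theorem 2 and Lemma 2.1(4). Lemma 2.1(1) gives $L\in\mathcal C$. ∎

## 5. Sol geometry

**Lemma 5.1.** *A Sol-limit group is either polycyclic, or it contains $\mathbb Z\wr\mathbb Z$ and is not finitely presented. The second case occurs.*

*Proof.* Let $S$ be a finitely generated subgroup of $\prod_\omega(\mathbb Z^2\rtimes_{A_i}\mathbb Z)$, where $A_i\in\mathrm{SL}_2(\mathbb Z)$ has eigenvalues $\lambda_i^{\pm1}$ with $\lambda_i>2$. Put $N=S\cap\prod_\omega\mathbb Z^2$ and $Q=S/N$. Then $Q$ is free abelian of finite rank, and $N$ is a finitely generated $\mathbb ZQ$-module. We may assume that both are non-trivial.

An element $q=(n_i)$ of $Q$ acts by the matrices $A_i^{n_i}$. Put $\lambda_i(q)=\lambda_i^{n_i}$.

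*Case 1: $\lim_\omega\lambda_i(q)<\infty$ for all $q\in Q$.* Each sequence $(n_i)$ is then a.s. constant, so $Q$ is cyclic. The trace of a generator $q$ is a.s. a fixed integer $\tau$. Thus $q^2-\tau q+1$ annihilates $N$. It follows that $N$ is a finitely generated group and $S$ is polycyclic.

*Case 2: $\lim_\omega\lambda_i(q)=\infty$ for some $q\in Q$.* This occurs, for instance, if $\lambda_i\to\infty$ and $S$ is generated by the standard generators.

For each non-zero integral Laurent polynomial $f$, the numbers $f(\lambda_i(q)^{\pm1})$ are a.s. non-zero. So $f(q)$ acts injectively on $N$. A lift of $q$ and any non-zero element of $N$ therefore generate $\mathbb Z\wr\mathbb Z$.

Suppose that $S$ is finitely presented. The theorem of Bieri and Strebel [BS] then says the following. For every non-zero homomorphism $\chi\colon Q\to\mathbb R$, the module $N$ is finitely generated over the monoid ring of $\{\chi\ge0\}$ or over that of $\{\chi\le0\}$.

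Let $r_i$ be the maximum of $|\log\lambda_i(b)|$ over the elements $b$ of a fixed basis of $Q$. Then $\lim_\omega r_i=\infty$, and
$$\chi(q)=\lim\nolimits_\omega \log\lambda_i(q)/r_i$$
defines a non-zero homomorphism.

Suppose that $a_1,\dots,a_k$ generate $N$ over $\{\chi\ge0\}$. For $a\in N$, let $c_i(a)$ be the absolute value of the contracting coordinate of its $i$th term, in an eigenbasis of $A_i$. The eigenlines are irrational, so $m_i=\max_jc_i(a_j)$ is a.s. positive.

We have $c_i(qa)=\lambda_i(q)^{-1}c_i(a)$. Writing any $a\in N$ in terms of the generators and using the triangle inequality gives
$$\lim\nolimits_\omega\log(c_i(a)/m_i)/r_i\le0.$$
Now choose $j$ with $c_i(a_j)=m_i$ a.s., and $q$ with $\chi(q)<0$. For $a=qa_j$ this limit is $-\chi(q)>0$, a contradiction. The expanding coordinate excludes $\{\chi\le0\}$ in the same way. ∎

## 6. Proofs of Theorem 1 and Corollary 3

Subgroups $\Gamma_i'\le\Gamma_i$ of uniformly bounded index give a finite-index subgroup of the ultraproduct. So in proving membership of $\mathcal C$ or $\mathcal C^+$ we may pass to covers of bounded degree.

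**Step 1: closed orientable prime manifolds.** By geometrization, a sequence of such manifolds a.s. falls into one of the following cases.

- *Non-geometric.* Pass to covers in $\mathcal N$ and use Proposition 4.2.
- *Hyperbolic.* Use Theorem 2.
- *$\mathbb H^2\times\mathbb R$ or $\widetilde{\mathrm{SL}}_2$.* A subgroup of index at most 2 is a central extension of a Fuchsian group. Use Theorem 2 and Lemma 2.1(4).
- *$S^3$, $S^2\times\mathbb R$, $\mathbb E^3$ or Nil.* A subgroup of uniformly bounded index is nilpotent of class at most 2. So the limit group is virtually nilpotent.
- *Sol.* A subgroup of index at most 8 is a lattice of Sol.

The limit group lies in $\mathcal C$ in the first four cases, and in $\mathcal C^+$ in the last.

In the first four cases the sequence factors, because the limit group is finitely presented. In the last case all the groups embed in $\mathrm{GL}_{24}(\mathbb R)$, so the sequence factors by Hilbert's basis theorem. The family of Step 1 is therefore equationally noetherian.

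**Step 2: free products.** Let $\mathcal F$ be the family of finite free products of the groups in Step 1, acting on their Bass–Serre trees. It is uniformly acylindrical, and it is equationally noetherian by Theorem 2.2.

By Lemma 2.5, a non-divergent limit group over $\mathcal F$ acts on a tree with trivial edge stabilizers. Finitely generated subgroups of its vertex stabilizers are limit groups as in Step 1. By Lemmas 2.1(1) and 2.4, all limit groups over $\mathcal F$ lie in $\mathcal C^+$.

Let $\mathcal F_0\subset\mathcal F$ consist of the free products with no Sol factor. The same argument shows that all limit groups over $\mathcal F_0$ lie in $\mathcal C$.

**Step 3: arbitrary manifolds.** Let $G'\le G$ be the preimage of the ultraproduct of the orientation subgroups. It has index at most 2 and contains the kernel of $G\to L$. So it suffices to prove (a) and the first assertion of (c) for $G'$, taking the latter in the form "$L\in\mathcal C$".

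By [Sc], $\phi_i(G')$ is a.s. the fundamental group of a compact orientable 3-manifold. It is therefore a finite free product of groups as in Step 1 and groups $\pi_1N$, where $N$ is compact, orientable and irreducible with non-empty incompressible boundary.

Each $\pi_1N$ embeds in the fundamental group of the double of $N$, which is closed, orientable and irreducible. This double is not a Sol manifold. Indeed, if its group is virtually solvable, then $N$ is an interval bundle over a torus or Klein bottle, and the double is flat.

Thus $\phi_i(G')$ embeds in a member of $\mathcal F$. If it contains no lattice of Sol, it embeds in a member of $\mathcal F_0$. Step 2 now gives (a) and the first assertion of (c). The second assertion of (c) follows from Lemma 5.1.

**Step 4: the equivalences.** Condition (4) implies (2) by Lemma 2.1. Condition (2) implies (1), and it implies (3) because $\mathbb Z\wr\mathbb Z$ is not finitely presented.

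Each of (1) and (3) passes to finite-index subgroups. Each also passes to the vertex groups of a finite graph of groups with virtually polycyclic edge groups; for (1), see [GL, §4.2]. So if $L\in\mathcal C^+$ satisfies (1) or (3), then so does every Sol-limit group used in its construction. These groups are polycyclic by Lemma 5.1, hence basic, and so $L\in\mathcal C$. This proves Theorem 1. ∎

**Proof of Corollary 3.** Let $\mathcal K$ be the closure, in the compact metrizable space $2^G$, of the set of kernels of the homomorphisms in question. For $N\in\mathcal K$, the group $G/N$ is the limit group of a sequence of such homomorphisms. It lies in $\mathcal C$ by Theorem 1(c) or Theorem 2.

In particular $N$ is the normal closure of a finite set, so $\{N'\in\mathcal K:N'\supseteq N\}$ is open in $\mathcal K$. Finitely many of these sets cover $\mathcal K$, and the corresponding groups $G/N$ are the required quotients. ∎

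## 7. Algebraic graphs of groups

**Proof of Theorem 4.** By Theorem 2.2 it suffices to show that a non-divergent sequence $\phi_i\colon G\to\Gamma_i$ factors. Take $L\le\Delta$ and $Y$ as in Lemma 2.5.

Let $\mathbb K$ be the ultraproduct of the fields $K_i$, so that $\Gamma_v^*\le\mathrm{GL}_n(\mathbb K)$. For an oriented edge $e$ from $v$ to $w$, let $P_e^*\le\Gamma_v^*$ and $P_{\bar e}^*\le\Gamma_w^*$ be the two images of the edge group. Let $\theta_e\colon P_e^*\to P_{\bar e}^*$ be the isomorphism between them.

The choices made in Bass–Serre theory alter the given data only by conjugations in vertex groups, and these preserve the degree bounds. Polynomials of degree at most $d$ span a space of bounded dimension. Hence $P_e^*$ is cut out in $\Gamma_v^*$ by finitely many polynomials over $\mathbb K$, and $\theta_e$ is given by polynomials over $\mathbb K$. Their $i$th coordinates a.s. define $P_{e,i}$ and $\theta_{e,i}$.

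Write the images in $L$ of a finite generating set of $G$ as words in the stable letters and finitely many elements $g_1,\dots,g_r$ of vertex groups. Let $R\subset\mathbb K$ be the ring generated by the entries of the $g_j^{\pm1}$ and the coefficients of all the polynomials above.

By Hilbert's basis theorem, $R$ is a finitely presented ring. So a.s. there is a ring homomorphism $\sigma_i\colon R\to K_i$ that sends each of these generators to its $i$th coordinate. Fix such an $i$, for which the coordinates of our data are also as described above. Define
$$H_v=\{g\in\Gamma_v^*\cap\mathrm{GL}_n(R):\ \sigma_i(g)\in\Gamma_{v,i}\}.$$
This is a subgroup, and it contains each $g_j$ chosen from $\Gamma_v^*$.

Let $g\in H_v\cap P_e^*$. Then $\sigma_i(g)$ lies in $\Gamma_{v,i}$ and satisfies the equations of $P_{e,i}$, so $\sigma_i(g)\in P_{e,i}$. Both $\theta_e(g)$ and $\theta_e(g^{-1})$ have entries in $R$, and
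$$\sigma_i(\theta_e(g))=\theta_{e,i}(\sigma_i(g))\in\Gamma_{w,i}.\tag{4}$$
Thus $\theta_e(g)\in H_w$. Applying the same argument to $\bar e$ gives
$$\theta_e(H_v\cap P_e^*)=H_w\cap P_{\bar e}^*.$$

We obtain a graph of groups over $Y$ with vertex groups $H_v$ and edge groups $H_v\cap P_e^*$. Its reduced words are reduced in $\Delta$. So its fundamental group $H$ is a subgroup of $\Delta$, and $H$ contains $L$.

By (4), the maps $\sigma_i|_{H_v}$ and $t_e\mapsto t_{e,i}$ define a homomorphism $H\to\Gamma_i$. For almost all $i$, the composition $G\to L\le H\to\Gamma_i$ agrees with $\phi_i$ on the generators. So the sequence factors. ∎

**Proof of Corollary 5.** A graph $n$-manifold in the sense of [FLS] is glued along boundary tori from pieces $N\times T^{n-m}$, where $N$ is a truncated finite-volume hyperbolic $m$-manifold with toric cusps. It is *irreducible* if, in each gluing torus, the fibre subgroups $\pi_1T^{n-m}$ from the two sides intersect trivially.

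Cusp subgroups form a malnormal family. So an element fixing two distinct edges at a vertex of the Bass–Serre tree lies in the fibre subgroup of that vertex. Irreducibility then makes the action 2-acylindrical.

Each vertex group embeds in $\mathrm O(m,1)\times\mathbb R^{n-m}\le\mathrm{GL}_{n+2}(\mathbb R)$. Each incident edge group is the intersection of the vertex group with a unipotent group $\exp\mathfrak n\cong\mathbb R^{n-1}$, and is a lattice in that group. The group $\exp\mathfrak n$ is defined by the conditions
$$(g-1)^3=0,\qquad \log g:=(g-1)-\tfrac12(g-1)^2\in\mathfrak n.$$

An isomorphism between two such lattices has the form $\exp\circ A\circ\log$, where $A$ is linear and $\exp X=1+X+\frac12X^2$. It is therefore polynomial of degree at most 4.

So the groups lie in $\mathcal A(n+2,4,2)$, and Theorem 4 applies. The Hopf property follows from the chain condition. ∎

By (J3) and (J4), the Seifert vertex groups of a manifold in $\mathcal N$ embed in $\mathrm O(2,1)\times\mathbb R$ in the same way. The groups of $\mathcal N$ thus lie in $\mathcal A(5,4,2)$, so Theorem 4 also contains the essential case of [GHL, Theorem A].
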